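# Wild Subgroups Everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random group, at any density strictly between 0 and 1/2, has a finitely generated subgroup with unsolvable membership problem, and a finitely generated subgroup which is not finitely presented. These subgroups lie inside quasiconvex copies of lattices in hyperbolic buildings of arbitrarily large thickness. The same lattices show that the first $\ell^2$-Betti number of a random group is zero.

## 1. Introduction

Dehn's solution of the word and conjugacy problems for surface groups grew into small cancellation theory, and then into the theory of hyperbolic groups, where both problems are always solvable. Subgroups are another matter. Rips [Ri] showed that a small cancellation group can have a finitely generated subgroup with unsolvable membership problem, or one with no finite presentation.

Rips writes this behavior into the relators by hand. One might therefore expect that wild subgroups have to be put in on purpose, and that a group chosen at random has none. We show that almost every presentation with exponentially many relators has them.

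### 1.1. Random groups

Fix $k\ge2$, a free group $F$ on $x_1,\dots,x_k$, and a *density* $0<D<1/2$. Given $n$, put $\ell=\lfloor(2k-1)^{Dn}\rfloor$, and choose $r_1,\dots,r_\ell$ independently and uniformly from the cyclically reduced words of length $n$. The group
$$G=\langle x_1,\dots,x_k\mid r_1,\dots,r_\ell\rangle$$
is a *random group at density $D$*. A property holds *with overwhelming probability* if its probability tends to 1 as $n\to\infty$. Gromov [Gr] discovered that, with overwhelming probability, $G$ is infinite and hyperbolic and its presentation is aspherical. In the *few relators model*, $\ell$ is held fixed instead.

### 1.2. Subgroups of random groups

A subgroup has *solvable membership problem* if some algorithm decides which words represent its elements. A group is *coherent* if its finitely generated subgroups are finitely presented.

**Question 1.2.1.** Does every finitely generated subgroup of a random group have solvable membership problem? Is a random group coherent?

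The following is known.

1. In the few relators model, infinite index subgroups of any fixed rank are free and quasiconvex, by Arzhantseva–Ol'shanskii [AO] and Arzhantseva [Ar].
2. At every density, random groups contain quasiconvex surface groups, by Calegari–Walker [CWa], and quasiconvex acylindrical 3-manifold groups, by Calegari–Wilton [CWi]. These subgroups are themselves coherent, with solvable membership problem.
3. One-relator groups are coherent, by Jaikin-Zapirain–Linton [JL]. So are few-relator random groups of negative Euler characteristic, by Kielak–Kropholler–Wilkes [KKW].
4. For $D<1/6$ a random group is virtually special [OW, Ag], and is then incoherent by a theorem of Fisher–Linton–Sánchez-Peralta [FLS]. This route is closed for $D>1/3$, where the group has property (T) [Żu, KK].

As far as we know, the first half of the question was open at every density, and the second for $D\ge1/6$. We answer both.

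**Wild Subgroups Theorem 6.3.1.** *Fix $k\ge2$ and $0<D<1/2$. With overwhelming probability, a random group at density $D$ contains a finitely generated subgroup with unsolvable membership problem, and a finitely generated subgroup which is not finitely presented.*

In particular random groups are not subgroup separable, since a finitely generated separable subgroup of a finitely presented group has solvable membership problem.

### 1.3. Lattices

Let $A_i$, for $i\in\mathbb Z/p$, be cyclic groups of order $q$. The group
$$\Gamma(p,q)=\langle A_1,\dots,A_p\mid [A_i,A_{i+1}]=1\rangle$$
is a uniform lattice in Bourdon's right-angled hyperbolic building [Bo]. Mackay [Ma] found quasi-isometrically embedded branched planes in random groups of low density. We find whole buildings, with cocompact stabilizers, at every density.

**Lattice Theorem 5.1.1.** *Fix $k\ge2$, $0<D<1/2$, an even integer $p\ge\max(800,4/D)$, and any $q\ge2$. With overwhelming probability, a random group at density $D$ contains a quasi-isometrically embedded subgroup isomorphic to a finite index subgroup of $\Gamma(p,q)$.*

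The point is that $p$ depends only on $D$, while $q$ is arbitrary. For $q\ge p$ the subgroup has positive Euler characteristic, unlike those of [CWa, CWi]. There are also enough of these lattices to control the whole group.

**Betti Number Theorem 7.1.1.** *With overwhelming probability, a random group at density $0<D<1/2$ has $b_1^{(2)}=0$ and $b_2^{(2)}=\ell-k+1$.*

For $D>1/3$ this already follows from property (T).

### 1.4. Plan of the paper

Our method comes from Calegari–Wilton [CWi], who build on [CWa]. They glue copies of a relator along long segments to form a *thin spine*. Pseudorandomness lets them do this with a small error, which they then correct. A count of degrees of freedom shows that the other relators impose no accidental relation on the spine.

In §2 we define spines with $q$ sheets along every edge. Capping them off gives quotients of buildings.

The spine of [CWi] has total length $O(n)$, so few words can be read on it, and the other relators miss them all. We have no such bound on the size of our spines. Instead we show in §3 that *one* randomly labelled piece of bounded size is very unlikely to meet an accidental relation.

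In §4 we prove the Branched Spine Theorem by random matching with correction. We match many more pieces than we need, remove the accidents, and use the surplus to restore the exact valence. The Lattice Theorem follows in §5.

In §6 we fit a version of Rips's construction inside $\Gamma(p,q)$ and prove the main theorem. The Betti numbers are computed in §7.

## 2. Spines

### 2.1. Polygonal complexes

**Definition 2.1.1.** Fix $p\ge8$. A *$p$-complex* is a connected 2-complex whose vertices and oriented edges have types in $\mathbb Z/p$, such that:

1. an edge of type $i$ runs from a vertex of type $i-1$ to a vertex of type $i$;
2. the boundary of each face is a path of $p$ edges, of types $1,\dots,p$; and
3. no *corner* (pair of consecutive edges of a face) belongs to two faces.

The links are simple bipartite graphs. Making each face a regular right-angled hyperbolic polygon therefore gives a locally CAT($-1$) metric. Pieces are single edges, so a $p$-complex also satisfies $C'(1/6)$.

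The building $\Delta(p,q)$ is a simply connected $p$-complex with links $K_{q,q}$. Its faces are the elements $g\in\Gamma(p,q)$. Its edges of type $i$ are the cosets $gA_i$, and its vertices of type $i$ are the cosets $gA_iA_{i+1}$.

We use the following form of Greendlinger's lemma. A *spur* of a disk diagram is a vertex of valence 1. A *shell* is a face whose boundary consists of one arc of the boundary of the diagram and at most three pieces. A *ladder* is a linear chain of faces and edges, with a spur or shell at each end.

**Theorem 2.1.2** (McCammond–Wise [MW, Thm. 9.4]). *A reduced disk diagram over a $C'(1/6)$ complex is a vertex, a single face or a ladder, or else it has at least three spurs and shells in total.*

### 2.2. Tracks and colorings

Let $X$ be a $p$-complex, and fix $i$. Form a graph with a vertex for each edge of $X$ of type $i\pm1$, and an edge for each face, joining its sides of types $i-1$ and $i+1$. The components of this graph are the *$i$-tracks*.

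An $i$-track maps to the subgraph of $X$ made of edges of type $i$. A face goes to its side of type $i$. An edge of type $i-1$ goes to its terminal vertex, and an edge of type $i+1$ to its initial vertex. This map is an immersion, by condition 3.

A *coloring* assigns an element of $A_i$ to each $i$-track, in such a way that distinct vertices of $i$-tracks with the same image in $X$ lie on tracks of different colors. If $\sigma$ is a face or an edge of type $i\pm1$, write $c_i(\sigma)$ for the color of its $i$-track.

**Lemma 2.2.1** (Developing map). *A coloring determines a homomorphism $\pi_1X\to\Gamma(p,q)$ and an equivariant, locally injective, type-preserving map $\tilde X\to\Delta(p,q)$. If a path $e_1e_2e_3$ of types $i-1,i,i+1$ maps into the boundary of a face, then $c_i(e_1)=c_i(e_3)$.*

*Proof.* Let $v$ be a vertex of type $i$. Let $e,e'$ be incident edges of types $i,i+1$, and let $f$ be an incident face. Put
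$$g(v,e)=c_{i+1}(e),\qquad g(v,e')=c_i(e'),\qquad g(v,f)=c_i(f)c_{i+1}(f).$$
For a side $e$ of $f$ of type $i$, put $g(e,f)=c_i(f)$. Since $A_i$ and $A_{i+1}$ commute, $g$ is a 1-cocycle on the barycentric subdivision. So there is an equivariant function $h$ from cells of $\tilde X$ to $\Gamma(p,q)$ with $h(\sigma)=h(\tau)g(\tau,\sigma)$ whenever $\tau\subset\sigma$.

Send $f$, $e$, $v$ to $h(f)$, $h(e)A_i$, $h(v)A_iA_{i+1}$ respectively. The definition of a coloring says that this map is injective on the edges at each vertex. Hence it is injective on links.

The only face containing the images of $e_1$ and $e_2$ is $h(e_2)c_i(e_1)$. The only face containing the images of $e_2$ and $e_3$ is $h(e_2)c_i(e_3)$. This gives the last claim. ∎

### 2.3. Branched spines

From now on $p=2t$, where $t\ge\max(400,2/D)$, and $q\ge2$ is fixed.

**Definition 2.3.1.** A *pattern* is a finite bipartite graph $J$ whose vertices are *hubs* and *junctions*. Each junction has a type in $\mathbb Z/t$, and each hub $c$ is adjacent to exactly one junction $s_i(c)$ of each type $i$. The pattern is *regular* if every junction has valence $q$.

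The *spine* $Z(J)$ is the following graph.

- Each junction $s$ gives two vertices $s^-,s^+$, and $q$ *long edges* $(s,1),\dots,(s,q)$ from $s^-$ to $s^+$.
- Each hub $c$ gives $t$ *short edges* $(c,i)$, running from $s_i(c)^+$ to $s_{i+1}(c)^-$.

The complex $Y(J)$ is obtained by attaching, for each hub $c$ and each $1\le y\le q$, a face $(c,y)$ along
$$(s_1(c),y)\,(c,1)\,(s_2(c),y)\,(c,2)\cdots(s_t(c),y)\,(c,t).$$
We call $y$ the *sheet*. Thus $Y(J)$ consists of $q$ identical sheets, glued along the short edges. No corner belongs to two faces.

**Lemma 2.3.2** (Regular spines give lattices). *If $J$ is connected and regular, then $\pi_1Y(J)$ is isomorphic to a torsion-free subgroup of finite index in $\Gamma(2t,q)$.*

*Proof.* The complex $Y(J)$ is a $2t$-complex with links $K_{q,q}$. A track parallel to long edges consists of the $q$ faces of one hub. Color these tracks so that the $q$ hubs at each junction get different colors. A track parallel to short edges lies in one sheet, and we color it by that sheet.

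The developing map is then a local isomorphism, hence an isomorphism onto $\Delta(2t,q)$. So $\pi_1Y(J)$ is a subgroup of $\Gamma(2t,q)$ acting freely and cocompactly on the building. ∎

### 2.4. Realizations

Put $\lambda=\lfloor n/(t+1)\rfloor$, and write $n-t\lambda=\mu_1+\dots+\mu_t$ with the $\mu_i$ as equal as possible. Give long edges length $\lambda$, and give $(c,i)$ length $\mu_i$. Each face then has perimeter $n$. For large $n$, every edge has length between $n/(2t^2)$ and $\lambda$.

Let $\Sigma$ be the set of reduced words of length $\lambda$ which begin and end with $x_1$. Let $W$ be the set of $t$-tuples of reduced words, of lengths $\mu_1,\dots,\mu_t$, each of which begins and ends with $x_1$.

A *labelling* of $J$ assigns an element of $\Sigma$ to each long edge, and an element of $W$ to the $t$ short edges of each hub. Every face then reads a cyclically reduced word of length $n$.

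A *realization* of $J$ is a labelling together with an index $j$ for each face, such that the face reads $r_j$. A realization gives a map from $Y(J)$ to the presentation complex of $G$.

An edge path $\gamma$ in $Z(J)$ is *efficient* if it does not backtrack, and does not run along the boundary of a face for length more than $n/2$. We write $|\gamma|$ for its length, and $|\gamma|_G$ for the word length in $G$ of its label.

## 3. Degrees of freedom

### 3.1. Ollivier's estimates

**Theorem 3.1.1** (Ollivier [Ol2, Thm. 2 and Cor. 3]). *Fix $\epsilon>0$. With overwhelming probability, every reduced van Kampen diagram over $G$ with $m$ faces has boundary length at least $(1-2D-\epsilon)nm$, and $G$ is $\delta$-hyperbolic with $\delta\le4n/(1-2D)$.*

We apply this with $\epsilon=1/2-D$.

Recall that local quasigeodesics in a hyperbolic space are global quasigeodesics, once the local scale is large enough [CDP, Ch. 3, Thm. 1.4]. Fix an integer $L=L(D)$ with the following property. In a $4/(1-2D)$-hyperbolic geodesic space, every path which is a $(2,1)$-quasigeodesic on intervals of length $L-1$ is a quasigeodesic, with uniform constants.

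**Definition 3.1.2.** A realization is *good* if $|\gamma|_G\ge|\gamma|/2$ for every efficient path $\gamma$ of length at most $Ln$. Otherwise it is *bad*.

### 3.2. A fixed word has no shortcut

The next lemma is the counting argument of Gromov and Ollivier [Gr, Ol1], with some letters prescribed.

A *scheme* consists of $m$ based oriented $n$-gons, each carrying a name, where names may repeat. It has $I$ disjoint pairs of edges, each pair glued in a specified direction, and $P$ further edges marked with letters. We require that two glued edges never occupy the same position in polygons of the same name.

The scheme is *fulfilled* if we can assign distinct indices to the names so that the corresponding relators respect the gluings and the marks.

**Lemma 3.2.1** (Counting constraints). *If $I+P\ge mn/2$, a scheme is fulfilled with probability $O\big((2k-1)^{-(1/2-D)n}\big)$. The implied constant depends only on $k$ and $m$.*

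*Proof.* Number the names so that their multiplicities satisfy $m_1\ge m_2\ge\cdots$. Order edges by name, and then by position. Call an edge *constrained* if it is marked, or is the later member of a glued pair. Let $\kappa_i$ be the largest number of constrained edges on a polygon named $i$. Then $\sum m_i\kappa_i\ge I+P$.

Reveal the relators one letter at a time. A constrained edge has its letter dictated by what came before. So a given relator fits name $i$, given the earlier ones, with probability $O((2k-1)^{-\kappa_i})$. Hence the first $i$ names can be fulfilled with probability $O((2k-1)^{S_i})$, where $S_i=\sum_{j\le i}(Dn-\kappa_j)$.

Summation by parts gives
$$\sum_i(m_i-m_{i+1})S_i=\sum_i m_i(Dn-\kappa_i)\le-(1/2-D)mn.$$
The coefficients on the left are nonnegative, with sum $m_1\le m$. So some $S_i\le-(1/2-D)n$. ∎

**Lemma 3.2.2** (No shortcut). *Fix an integer $m$. Let $R_0$ be a set of at most $m$ cyclically reduced words of length $n$, and put $G_0=\langle F\mid R_0\rangle$. Let $w$ be a reduced word of length at most $Ln$. Let $R_1$ consist of at most $\ell$ independent random relators of length $n$.*

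*With probability $1-o(1)$, uniformly in $R_0$ and $w$, the following holds. If $\sigma$ is a reduced word and $w\sigma^{-1}$ bounds a diagram over $R_0\cup R_1$ with at most $m$ faces, then $|w|_{G_0}\le|\sigma|$.*

*Proof.* Take such a diagram with the fewest faces, so that it is reduced. Group the $R_1$-faces into *regions*, the classes generated by sharing an edge. Consider a region with $m'$ faces. Its edges are of three kinds:

- $I$ edges with the region on both sides;
- $P$ edges whose other side is on $w$ or on an $R_0$-face; and
- $B$ edges whose other side is on $\sigma$.

Thus $2I+P+B=m'n$. The region determines a fulfilled scheme, with the $P$ edges marked.

The diagram has at most two spurs. By Euler's formula it therefore consists of $O(m)$ arcs. Each marked arc reads a subword of $w^{\pm1}$ or of a cyclic word in $R_0^{\pm1}$. So the scheme belongs to a list which depends only on $R_0$ and $w$, and has size polynomial in $n$.

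By Lemma 3.2.1, with probability $1-o(1)$ every fulfilled scheme on this list has $I+P<m'n/2$. In that case every region satisfies $P<B$.

Now remove the open faces of every region, together with its open $I$-edges and $B$-edges. Every region has a $B$-edge, so what remains has connected complement in the plane. Its component containing $w$ is therefore a disk diagram over $R_0$, with boundary $w\sigma'^{-1}$ for some path $\sigma'$. Each side of an edge traversed by $\sigma'$ either is a surviving part of $\sigma$, or faces a removed region. Hence
$$|\sigma'|\le|\sigma|-\sum B+\sum P\le|\sigma|.\qquad∎$$

### 3.3. Generic labellings

Put $h=\lfloor n/(100t^2)\rfloor$, so that every edge has length at least $50h$. A labelling is *generic* if no word of length $h$ occurs twice among the labels of the edges, read in both directions.

**Lemma 3.3.1** (Small cancellation). *Given a generic labelling of a pattern, let $G_0$ be the quotient of $F$ by the words on its faces. Then $|\gamma|_{G_0}\ge|\gamma|/2$ for every efficient path $\gamma$.*

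*Proof.* Let $\gamma$ be any path without backtracking, and let $w$ be the free reduction of its label. Fewer than $h$ letters cancel at each end of each edge. So each edge leaves a *block* of at least $48h$ letters in $w$, and $|w|\ge0.96|\gamma|$.

Suppose a subword $u$ of $w$ is also read around a face $f$. Each block inside $u$ contains $h$ consecutive letters lying on a single edge of $f$. By genericity, that is the same oriented edge, in the same position. Two consecutive blocks then give consecutive edges of $f$. We conclude that $\gamma$ runs along $\partial f$ for all the blocks contained in $u$.

This has two consequences. First, let $\gamma$ go around a face. If $|u|\ge3\lambda$, then $u$ contains two consecutive blocks. These form a corner, which determines the face and the position. So pieces are shorter than $3\lambda<n/100$, and $G_0$ is $C'(1/100)$. Second, if $\gamma$ is efficient, then $|u|\le n/2+2\lambda<0.51n$.

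Now let $\gamma$ be efficient. Let $\sigma$ be a geodesic word for $w$ in $G_0$, and take a reduced diagram for $w\sigma^{-1}$. The outer arc of a shell is longer than $0.97n$, so it lies inside neither $w$ nor $\sigma$. Spurs and shells can therefore occur only at the two points where $w$ meets $\sigma$.

By Theorem 2.1.2 the diagram is a single face or a ladder, with sides $w$ and $\sigma$. Each face has at most $0.51n$ of its boundary on $w$, and hence at least $0.47n$ on $\sigma$. Therefore $|\sigma|\ge\frac{47}{51}|w|\ge|\gamma|/2$. ∎

## 4. The Branched Spine Theorem

**Theorem 4.0.1** (Branched Spine Theorem). *Fix $\epsilon>0$. With overwhelming probability, all but a proportion $\epsilon$ of the tuples $(a_1,\dots,a_q)\in\Sigma^q$ have the following property. There is a connected regular pattern with a good realization, in which the long edges of some junction are labelled $a_1,\dots,a_q$.*

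The rest of this section is the proof. Throughout, $o(1)$ refers to $n\to\infty$ with all other parameters fixed.

### 4.1. Pseudorandomness

Let $\mathcal C$ be the set of cyclically reduced words of length $n$. Fix an element of $W$, a type $i$, and a word in $\Sigma$. Consider the relators which can be read around a face with these short labels and this $i$th long label. Their expected number is
$$z=\ell\,|\Sigma|^{t-1}/|\mathcal C|.$$
We have $n-(t-1)\lambda<2n/(t+1)+t$ and $2/(t+1)<D$, so $z$ grows exponentially in $n$.

There are only exponentially many choices of the fixed data. By Chernoff's inequality, with overwhelming probability *all* these numbers are $(1+o(1))z$. We then call the relators *pseudorandom*.

### 4.2. Most trees are good

An efficient path of length at most $Ln$ has at most $v_0=2t^2L$ edges. For $v\ge1$ put
$$R_v=|\Sigma|^q\,(|W|z^q)^v.$$

**Proposition 4.2.1.** *With overwhelming probability, every pattern which is a tree with $v\le v_0$ hubs has $(1+o(1))R_v$ realizations, of which $o(R_v)$ are bad.*

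*Proof.* There are finitely many such trees, so fix one. Order its hubs so that each hub after the first meets the earlier ones in a single junction.

Suppose the relators are pseudorandom. At each hub we choose short labels, in $|W|$ ways, and then $q$ relators. There are $(1+o(1))z|\Sigma|$ choices for each relator at the first hub, and $(1+o(1))z$ for each relator afterwards. This gives the total. The same count shows that only $O(R_v/z)$ realizations use an index twice.

For the remaining realizations we average over the relators. Fix distinct indices for the $qv$ faces. The tree has $(t-1)v+1$ junctions, so these indices give a realization with probability
$$\pi=|W|^v\,|\Sigma|^{q((t-1)v+1)}\,|\mathcal C|^{-qv}.$$
Note that $\ell^{qv}\pi=R_v$.

Condition on this event. The labels of the edges are now independent and uniform, and the other $\ell-qv$ relators are independent of them. Two given subwords of length $h$ agree with probability $O((2k-1)^{-h})$, and there are $O(n^2)$ pairs of positions. So the labelling is generic with probability $1-o(1)$.

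Fix a generic labelling, and let $R_0$ be the set of words on the faces. There are boundedly many efficient paths $\gamma$ of length at most $Ln$. Apply Lemma 3.2.2 to the reduced label of each, with $m\ge\max(qv,4L/(1-2D))$.

If the conclusion of Theorem 3.1.1 holds, then this label and a geodesic representing it in $G$ cobound a diagram with at most $m$ faces. So, outside an event of conditional probability $o(1)$, that conclusion implies
$$|\gamma|_G\ge|\gamma|_{G_0}\ge|\gamma|/2$$
for all these paths. The second inequality is Lemma 3.3.1.

Now sum over the choices of indices. The expected number of bad realizations with distinct indices, counted on the event of Theorem 3.1.1, is $o(R_v)$. Markov's inequality finishes the proof. ∎

From now on we fix pseudorandom relators satisfying this proposition.

### 4.3. Random matching

A *candidate* is a realization of the pattern with one hub. By pseudorandomness, for each $i$, the $q$ long labels of type $i$ of a uniformly random candidate take each value in $\Sigma^q$ with probability $(1+o(1))|\Sigma|^{-q}$.

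Fix an integer $\omega>2q/\epsilon$. Let $T$ be a large integer, depending on $n$, to be chosen shortly. A *slot* consists of a type in $\mathbb Z/t$, a tuple in $\Sigma^q$, and a *tag* in $\{1,\dots,T\}$. There are $S=t|\Sigma|^qT$ slots.

Choose $M=\omega S$ candidates, independently and uniformly, and give each of them $t$ independent uniform tags. Let $J_0$ be the pattern whose junctions are the slots and whose hubs are the chosen candidates. The junction $s_i(c)$ is the slot given by the type $i$, the long labels of $c$ of type $i$, and the $i$th tag of $c$. By construction, $J_0$ comes with a realization.

### 4.4. Correction

We remove three kinds of defect, starting with the deletion method of Erdős [Er].

*Bad subtrees.* Consider a set of $v\le v_0$ hubs which, together with all adjacent junctions, forms a tree. A given shape of tree requires $v-1$ coincidences of tags. By Proposition 4.2.1, the expected number of such trees with a bad realization is at most a constant times
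$$M^v\cdot\frac{o(R_v)}{R_1^v}\cdot T^{-(v-1)}=o(1)\,M\left(\frac{M}{|\Sigma|^qT}\right)^{v-1}=o(M).$$
This estimate is uniform in $T$. Delete one hub from each of these trees.

*Short cycles.* A cycle through $v$ hubs requires $v$ independent coincidences of tags. So the expected number of cycles through at most $v_0$ hubs is at most $\sum_{v\le v_0}(Mt/T)^v$. This does not depend on $T$, whereas $M$ is proportional to $T$. Choose $T$ so that the sum is at most $M/n$, and delete one hub from each such cycle.

*Small valence.* As long as some junction has valence less than $q$, delete it and the hubs adjacent to it. This removes at most $(q-1)S=(q-1)M/\omega$ hubs.

Call the result $J_1$. All its junctions have valence at least $q$. It has no cycle through at most $v_0$ hubs, and no bad subtree with at most $v_0$ hubs. For large $n$, the expected proportion of hubs deleted is less than $q/\omega<\epsilon/2$.

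### 4.5. Clearing denominators

Replace each hub $c$ of $J_1$ by $q$ copies $c^0,\dots,c^{q-1}$. Suppose a junction has neighbors $c_j$, for $j\in\mathbb Z/d$, where $d\ge q$. Replace it by $d$ junctions, the $j$th of which is adjacent to
$$c_j^0,\ c_{j+1}^1,\ \dots,\ c_{j+q-1}^{q-1}.$$
The result is a regular pattern $J_2$, with a locally injective map onto $J_1$. Pull the realization back to $J_2$.

We claim that this realization is good. An efficient path of length at most $Ln$ lies in the spine of a connected subpattern with at most $v_0$ hubs. The image of this subpattern in $J_1$ is a tree, since $J_1$ has no short cycles. By local injectivity, the subpattern is isomorphic to its image. That image is not bad, and the claim follows.

Finally, let $\mathcal B\subset\Sigma^q$ be the set of tuples which fail the conclusion of Theorem 4.0.1. It depends only on the relators. Every tuple on a junction of $J_1$ appears in a component of $J_2$. So every hub of $J_0$ whose tuple of type 1 lies in $\mathcal B$ must have been deleted. Taking expectations gives
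$$(1-o(1))\,|\mathcal B|/|\Sigma|^q<\epsilon/2.$$
This proves the Branched Spine Theorem. ∎

## 5. Injectivity

### 5.1. Proof of the Lattice Theorem

**Theorem 5.1.1** (Lattice Theorem). *Fix $k\ge2$, $0<D<1/2$, an even integer $p=2t\ge\max(800,4/D)$, and $q\ge2$. With overwhelming probability, every good realization of a connected regular pattern $J$ induces an injective quasi-isometric embedding $\pi_1Y(J)\to G$. In particular, $G$ contains a quasi-isometrically embedded copy of a finite index subgroup of $\Gamma(p,q)$.*

*Proof.* The realization gives an equivariant 1-Lipschitz map from the 1-skeleton of $\widetilde{Y(J)}$ to the Cayley graph of $G$. A geodesic edge path in this 1-skeleton projects to an efficient path in $Z(J)$.

Take a subsegment of such a geodesic, of length $s\le(L-1)n$, and extend it to the nearest vertices. Since the realization is good, the images of the endpoints of the subsegment are at distance at least $s/2-2\lambda\ge s/2-n$.

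Rescale all distances by $1/n$. By Theorem 3.1.1 and the choice of $L$, geodesics map to uniform quasigeodesics. So $\pi_1Y(J)\to G$ is a quasi-isometric embedding. Its kernel is finite, and hence trivial by Lemma 2.3.2.

The last assertion follows from Theorem 4.0.1 and Lemma 2.3.2. ∎

## 6. Wild subgroups everywhere

We now fix $p$, and find wild subgroups in $\Gamma(p,q)$ for large $q$. No randomness is involved until §6.3.

### 6.1. A Rips complex

The following is a variant of the constructions of Rips [Ri] and Wise [Wi], arranged to respect types.

**Proposition 6.1.1.** *For every $p\ge8$ and every nontrivial finitely presented group $Q$, there is a finite $p$-complex $X$ and a surjection $\pi_1X\to Q$ with finitely generated kernel. For $Q=\mathbb Z$ we may take $\chi(X)>0$.*

*Proof.* Choose a finite symmetric generating set $\mathcal X\subset Q\setminus\{1\}$ such that $Q$ is presented by the relations $xy=1$ and $xyz=1$ which hold among its elements. Any sufficiently large ball, with 1 removed, will do. For $\mathbb Z$ take $\mathcal X=\{\pm1\}$.

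*The complex.* Let $N$ be a large prime. The complex $X$ has one vertex of each type. For each type $i$ it has $N$ *plain* edges, indexed by $\mathbb Z/N$, and two *letter* edges $e_{x,i},e'_{x,i}$ for each $x\in\mathcal X$. The following paths are called *cores*:

(a) $e_{x,i-1}\,a\,e'_{x,i+1}$, for each $x$, each $i$, and each plain edge $a$ of type $i$;

(b) $e_{x,i}\,e'_{x,i+1}$, for each $x$ and $i$;

(c) $e_{x,1}e_{y,2}$ or $e_{x,1}e_{y,2}e_{z,3}$, for each relation $xy=1$ or $xyz=1$.

There are $m=O(N)$ cores. For each core $\kappa$, add two new *filler* edges $b,b'$, so that $b\kappa b'$ is a path. Add three faces, numbered $j=0,1,2$, which contain $b\kappa b'$, $b$ and $b'$ respectively. Their other sides are plain, and are chosen as follows.

Give the cores distinct pairs $(u,w)$, where $w\in\mathbb Z/N$, and $u$ is a multiple of 3 with $0\le u<N-2$. This is possible for large $N$. In face $j$, the remaining side of type $i\in\{1,\dots,p\}$ has index $u+j+iw$.

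We check that no corner is repeated. Two consecutive plain sides determine $(u+j,w)$, and hence the face, because $N>p$ is prime. A filler edge lies in two faces, and has different neighbors in them. A corner inside a core determines that core. So $X$ is a $p$-complex.

*The homomorphism.* Send $e_{x,i}$ to $x$, send $e'_{x,i}$ to $x^{-1}$, and send all other edges to 1. This defines a surjection $\pi_1X\to Q$.

Use the plain edges of index 0 and types $1,\dots,p-1$ as a spanning tree, so that each edge is an element of $\pi_1X$. Let $K$ be the subgroup generated by the plain edges. We show that $K$ is the kernel.

Faces 1 and 2 show that the filler edges lie in $K$. Face 0 then shows that every core lies in $K$. Apply this to the cores (b), and to the cores (a) in which $a$ is a tree edge. We find an element $g_x$ such that
$$e_{x,i}\in Kg_x\quad\text{and}\quad e'_{x,i}\in g_x^{-1}K\qquad\text{for all }i.$$
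The cores (a) now give $g_xKg_x^{-1}\subset K$.

The cores (c) therefore give $g_xg_y\in K$ or $g_xg_yg_z\in K$ for each relation. In particular $g_x^{-1}\in g_{x^{-1}}K$, so $g_x^{-1}Kg_x\subset K$ as well. Thus $K$ is normal. The quotient is generated by the $g_x$, and these satisfy the defining relations of $Q$. Hence $K$ is the kernel.

Finally, $\chi(X)=p-(pN+2p|\mathcal X|+2m)+3m$ and $m\ge p|\mathcal X|N$. For $|\mathcal X|=2$ and large $N$ this is positive. ∎

### 6.2. Embedding in the building

The next argument is modeled on the embeddings of special cube complexes due to Haglund and Wise [HW].

**Proposition 6.2.1.** *Let $X$ be a finite $p$-complex. Then some finite index subgroup of $\pi_1X$ embeds in $\Gamma(p,q)$ for all sufficiently large $q$.*

*Proof.* The group $\pi_1X$ is hyperbolic. Subdividing each face into $p$ squares makes $X$ a nonpositively curved square complex. By the theorems of Agol [Ag] and Haglund–Wise [HW], every quasiconvex subgroup of $\pi_1X$ is therefore separable.

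Let $\tau$ be an $i$-track. The map $\tau\to X$ is a local isometry, so $\pi_1\tau$ is quasiconvex. The components of the type $i$ subgraph of $\tilde X$ are trees, and $\tilde\tau$ is a subtree of one of them. So in the cover corresponding to $\pi_1\tau$, the track has the following property:

$(*)$ *it is embedded, and contains every edge of type $i$ whose endpoints it contains.*

By separability, $\tau$ together with its incident edges embeds in a finite intermediate cover, and $(*)$ holds there too. The property passes to further covers. After replacing $X$ by a finite regular cover, we may therefore assume that every track satisfies $(*)$.

Let $q$ be at least the number of tracks, and give distinct $i$-tracks distinct colors. This is a coloring, by $(*)$. We show that the developing map is injective on vertices, which implies that $\pi_1X\to\Gamma(p,q)$ is injective.

Suppose not. Then some nontrivial geodesic edge path $\gamma$ in the 1-skeleton of $\tilde X$ maps to a closed path. This closed path backtracks at most at its base point. By Theorem 2.1.2, some $p-3$ consecutive edges of $\gamma$ map into the boundary of a face of $\Delta(p,q)$.

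Take three consecutive edges $e_1,e_2,e_3$ among these, of types $i-1,i,i+1$. By Lemma 2.2.1, the edges $e_1$ and $e_3$ project to vertices of the same $i$-track of $X$. By $(*)$, the edge $e_2$ lies on that track. So $e_1e_2e_3$ lies on the boundary of a face of $\tilde X$.

Overlapping triples share a corner, so they give the same face. Thus $\gamma$ follows one face for $p-3>p/2$ edges, and is not a geodesic. ∎

### 6.3. Proof of the main theorem

**Theorem 6.3.1** (Wild Subgroups Theorem). *Fix $k\ge2$, $0<D<1/2$, and a nontrivial finitely presented group $Q$. With overwhelming probability, a random group $G$ at density $D$ contains finitely generated subgroups $K\lhd H$ such that $H/K$ is isomorphic to a finite index subgroup of $Q$.*

*Moreover, with overwhelming probability $G$ contains a finitely generated subgroup with unsolvable membership problem, and a finitely generated subgroup which is not finitely presented.*

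*Proof.* Fix an even $p\ge\max(800,4/D)$, and let $X$ be the complex of Proposition 6.1.1. By Proposition 6.2.1, a finite index subgroup of $\pi_1X$ embeds in $\Gamma(p,q)$, for some $q$ which does not depend on $n$. By the Lattice Theorem, with overwhelming probability a further finite index subgroup $H$ embeds in $G$.

Let $K$ be the kernel of $H\to Q$. It has finite index in the kernel of $\pi_1X\to Q$, so it is finitely generated. This proves the first statement.

Take $Q$ to have unsolvable word problem, using the Novikov–Boone theorem. Then $H/K$ has unsolvable word problem too. An algorithm deciding membership of $K$ in $G$ would solve it, so there is no such algorithm.

Now take $Q=\mathbb Z$, with $\chi(X)>0$. Since $X$ is aspherical, $H$ has cohomological dimension at most 2, and $\chi(H)>0$. If $K$ were finitely presented, then $H_*(K;\mathbb Q)$ would be finite-dimensional. The Wang sequence of $1\to K\to H\to\mathbb Z\to1$ would then give $\chi(H)=0$. So $K$ is not finitely presented. ∎

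## 7. Betti numbers

### 7.1. Lattices generate

We use two published facts.

- For fixed $p\ge5$ and all large $q$, we have $b_1^{(2)}(\Gamma(p,q))=0$, by Davis–Dymara–Januszkiewicz–Okun [DDJO]. The same then holds for finite index subgroups.
- A group generated by subgroups with $b_1^{(2)}=0$, whose common intersection is infinite, has $b_1^{(2)}=0$. This is due to Peterson–Thom [PT, Thm. 7.1].

**Theorem 7.1.1** (Betti Number Theorem). *With overwhelming probability, a random group $G$ at density $0<D<1/2$ has $b_1^{(2)}(G)=0$ and $b_2^{(2)}(G)=\ell-k+1$.*

*Proof.* Let $U$ be the set of reduced words of length 6 which begin and end with $x_1$. Each $u\in U$ is a prefix of the same number of words in $\Sigma$. Their proportion in $\Sigma$ is at least some $c=c(k)>0$.

Apply the Branched Spine Theorem with $\epsilon<c/2$, and with $q\ge4$ large enough that $b_1^{(2)}(\Gamma(2t,q))=0$. By averaging, we can fix all the entries of a tuple except $a_3$, so that the conclusion holds for all $a_3$ in a set $\mathcal A\subset\Sigma$ of proportion at least $1-\epsilon$.

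For each $a_3\in\mathcal A$, base the resulting complex at the given junction. Theorem 5.1.1 gives a subgroup of $G$, isomorphic to a finite index subgroup of $\Gamma(2t,q)$, which contains $a_1a_2^{-1}$ and $a_3a_4^{-1}$.

Let $H$ be the group generated by all these subgroups. They all contain $a_1a_2^{-1}$. This element is nontrivial because it labels an efficient path, and so it has infinite order. Hence $b_1^{(2)}(H)=0$.

We claim that $H$ has index at most 2. Let $u,u'\in U$. Since $2\epsilon<c$, there is a word $s$ with both $us$ and $u's$ in $\mathcal A$. Both words lie in $Ha_4$, so $Hu=Hu'$.

Work in the coset graph of $H$, and put $b=Hx_1$. Comparing words of $U$ which differ only in their second letter, we see that all letters other than $x_1^{-1}$ lead from $b$ to one vertex $b'$. Comparing words which agree from the fourth letter on, we see that all letters lead from $b'$ to one vertex. That vertex is $b$, since $x_1$ leads from $b$ to $b'$. In particular $x_1$ leads from $b'$ to $b$, so $x_1^{-1}$ leads from $b$ to $b'$. The graph therefore has at most two vertices.

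It follows that $b_1^{(2)}(G)=0$. Since $G$ is infinite and its presentation is aspherical, $b_2^{(2)}(G)=\chi(G)=\ell-k+1$. ∎

**Corollary 7.1.2.** *For $0<D<1/6$, with overwhelming probability a random group has a finite index subgroup which maps onto $\mathbb Z$ with finitely generated kernel.*

*Proof.* The group is virtually special [OW, Ag], and hence virtually residually finite rationally solvable. Kielak [Ki] proved that an infinite finitely generated group of this kind has such a subgroup exactly when $b_1^{(2)}=0$. ∎

### 7.2. Few relators

Positive density was used in §4.1, to fill faces with a bounded number of sides. Some such hypothesis is needed, since one-relator groups are coherent. We expect that a positive Euler characteristic is enough.

**Conjecture 7.2.1.** *In the few relators model with $\ell\ge k$, a random group has a finitely generated subgroup with unsolvable membership problem, with overwhelming probability.*

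## References

[Ag] I. Agol, *The virtual Haken conjecture* (with an appendix by Agol, Groves and Manning), Doc. Math. 18 (2013).

[AO] G. Arzhantseva and A. Ol'shanskii, *The class of groups all of whose subgroups with lesser number of generators are free is generic*, Math. Notes 59 (1996).

[Ar] G. Arzhantseva, *Generic properties of finitely presented groups and Howson's theorem*, Comm. Algebra 26 (1998).

[Bo] M. Bourdon, *Immeubles hyperboliques, dimension conforme et rigidité de Mostow*, Geom. Funct. Anal. 7 (1997).

[CWa] D. Calegari and A. Walker, *Random groups contain surface subgroups*, J. Amer. Math. Soc. 28 (2015).

[CWi] D. Calegari and H. Wilton, *3-manifolds everywhere*, arXiv:1404.7043.

[CDP] M. Coornaert, T. Delzant and A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, Springer, 1990.

[DDJO] M. Davis, J. Dymara, T. Januszkiewicz and B. Okun, *Weighted $L^2$-cohomology of Coxeter groups*, Geom. Topol. 11 (2007).

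[Er] P. Erdős, *Graph theory and probability*, Canad. J. Math. 11 (1959).

[FLS] S. Fisher, M. Linton and P. Sánchez-Peralta, *Coherent RFRS groups*, preprint.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Notes 182, 1993.

[HW] F. Haglund and D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[JL] A. Jaikin-Zapirain and M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025).

[Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[KKW] D. Kielak, R. Kropholler and G. Wilkes, *$\ell^2$-Betti numbers and coherence of random groups*, J. London Math. Soc. 106 (2022).

[KK] M. Kotowski and M. Kotowski, *Random groups and property (T): Żuk's theorem revisited*, J. London Math. Soc. 88 (2013).

[Ma] J. Mackay, *Conformal dimension via subcomplexes for small cancellation and random groups*, Math. Ann. 364 (2016).

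[MW] J. McCammond and D. Wise, *Fans and ladders in small cancellation theory*, Proc. London Math. Soc. 84 (2002).

[Ol1] Y. Ollivier, *Sharp phase transition theorems for hyperbolicity of random groups*, Geom. Funct. Anal. 14 (2004).

[Ol2] Y. Ollivier, *Some small cancellation properties of random groups*, Internat. J. Algebra Comput. 17 (2007).

[OW] Y. Ollivier and D. Wise, *Cubulating random groups at density less than 1/6*, Trans. Amer. Math. Soc. 363 (2011).

[PT] J. Peterson and A. Thom, *Group cocycles and the ring of affiliated operators*, Invent. Math. 185 (2011).

[Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[Wi] D. Wise, *Incoherent negatively curved groups*, Proc. Amer. Math. Soc. 126 (1998).

[Żu] A. Żuk, *Property (T) and Kazhdan constants for discrete groups*, Geom. Funct. Anal. 13 (2003).
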